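\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\proof}{\noindent{\em Proof: }}
\newcommand{\qed}{\hspace{\fill}$\square$\medskip}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Lip}{\mathrm{Lip}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\title{The Palis Finiteness Conjecture for\\ Iterated Function Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every iterated function system of two or more diffeomorphisms of a closed
manifold has an arbitrarily small smooth perturbation, with the same number of
maps, for which the chaos game has only finitely many attractors. From every
starting point the random orbit almost surely draws one of them and is
equidistributed with respect to its unique stationary measure. This proves the
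random version of Palis's finiteness conjecture for a fixed finite number of
maps, in every dimension and every smoothness class.
\end{abstract}

\section{Introduction}

The chaos game produces a picture by applying, at each step, a randomly chosen
map of an iterated function system (IFS). Barnsley and Vince \cite{BV} showed
that contractivity is not needed for this to work: if the IFS has an attractor
and the initial point is in its basin, the picture is almost surely that
attractor. This paper is about an IFS of diffeomorphisms of which nothing is
known in advance. Such a system may produce infinitely many different
pictures. The question is whether that can persist under perturbation.

For a single map this is the subject of a conjecture of Palis \cite{palis}. It
asserts that a dense set of systems have finitely many attractors, that these
carry stochastically stable physical measures, and that their basins cover
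almost every point. Newhouse \cite{newhouse} showed that ``dense'' cannot be
replaced by ``open and dense''. For randomly composed maps, finiteness is
known when the noise is absolutely continuous and nondegenerate \cite{araujo},
\cite{BNNT}, which requires a continuum of maps. For finitely many maps it is
known on the circle when there is no common invariant measure \cite{malicet},
and for systems whose Lyapunov exponents are all negative \cite{BM}. There are
also rigidity, ergodicity and equidistribution theorems under hyperbolicity
hypotheses, on surfaces \cite{BRH} and in or near the volume preserving
setting \cite{BZ}, \cite{DD}, \cite{DDZ}. DeWitt and Dolgopyat \cite{DD},
citing Palis's conjecture, call for an understanding of typical random
systems, and they single out tuples of fixed size. As far as we know, the
density of finiteness among all tuples of a fixed size has been open on every
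manifold of dimension at least two.

The main result, Theorem~\ref{mainthm}, proves it for every tuple size
$m\geq2$, on every closed manifold, and in the $C^r$ topology for every
$1\leq r\leq\infty$. There is no hypothesis of contraction, hyperbolicity or
volume preservation. The conclusion goes beyond the conjectured one in three
ways. It holds for almost every perturbation in an explicit random family. It
describes the orbit of every initial point and accounts for every stationary
measure. It also gives a stretched exponential rate of convergence. We do not
claim that the systems obtained form an open or residual set, and we do not
address the further clause of \cite{palis} on persistence in finite parameter
families. The proof says nothing about the original case $m=1$.

From \cite{BV} we take the setting, and one step of our proof resembles theirs. One bounds the
conditional probability of what happens in a block of steps, uniformly in the
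position and whatever the past, and then multiplies these bounds along the
blocks. There it shows that an orbit hits given targets. Here it shows, in
Lemma~\ref{isolated}, that an orbit avoids targets created by its own past. A
fixed random perturbation, evaluated at a place that is visited only once,
cannot be distinguished from fresh noise. In this way two maps acquire some of
the smoothing effect of a continuum of maps.

Several other ideas are borrowed. Perturbing at well separated points of an
almost periodic orbit follows Kaloshin and Hunt \cite{KH}, and we organize the
coincidences with the foldings of Stallings \cite{stallings}. The moment
estimate, in which paths with a singly visited site cancel and short cycles are
controlled beforehand, is modelled on the trace method for random graphs
\cite{bordenave}, \cite{MOP}. Lemma~\ref{regular} is a quantitative relative
of the asymptotic strong Feller property of Hairer and Mattingly \cite{HM}.

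The definitions and the random perturbation are in Section~\ref{typical}. That
section ends with Theorem~\ref{freethm}, which limits the approximate relations
that the perturbed maps can satisfy at a point. Section~\ref{chaos} derives
Theorem~\ref{mainthm} from it. The examples in Section~\ref{examples} show
what the theorem does and does not give.

\section{\label{typical}Typical iterated function systems}

We fix a smooth, compact, connected Riemannian manifold $\X$ without boundary,
of dimension $D\geq1$, with distance $d$. The supremum norm on $C(\X)$ is
$\|\cdot\|$, and $\Lip\,\psi$ is the Lipschitz constant of $\psi$.

\begin{definition}
An \textbf{IFS} is a system $\mathcal{F}=(\X;f_1,\dots,f_m)$ of $m\geq2$
diffeomorphisms of class $C^r$, where $1\leq r\leq\infty$. Let
$p=(p_1,\dots,p_m)$ be a probability vector, always with positive entries. The
\textbf{random orbit} of $x_0$ is given by $x_n=f_{i_n}(x_{n-1})$, where the
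letters $i_n$ are independent with law $p$. Its transition operator is
\[
T\psi=\sum_{i=1}^m p_i\,\psi\circ f_i .
\]
A probability measure $\nu$ is \textbf{stationary} if $\nu(T\psi)=\nu(\psi)$
for all $\psi\in C(\X)$. The extreme stationary measures are called
\textbf{ergodic}.
\end{definition}

Write $\mathcal{F}(B)=\bigcup_i f_i(B)$. We say that an orbit \textit{draws} a
compact set $A$ if the closure of $\{x_n : n\geq j\}$ converges to $A$ in the
Hausdorff metric as $j\to\infty$.

\begin{definition}\label{attractdef}
A \textbf{minimal set} is a nonempty compact set $A$ with
$\mathcal{F}(A)\subset A$ that contains no smaller such set. It is an
\textbf{attractor of the chaos game} if the probability that the random orbit
of $x_0$ draws $A$ tends to one as $d(x_0,A)\to0$.
\end{definition}

The perturbation is a sum of small independent bumps at all scales. Cover $\X$
by finitely many open sets, each with a smooth orthonormal frame defined near
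its closure. Choose an integer $t_*\geq3$ so that $4e^{-t_*}$ is less than the
injectivity radius and every ball of that radius lies in one of these sets.
For each integer $t\geq t_*$ let $\mathcal{C}_t$ be a maximal
$e^{-t}$-separated subset of $\X$. For $c\in\mathcal{C}_t$ let
$E_{t,c}(x):\mathbb{R}^D\to T_x\X$ be one of the frames defined on
$B(c,4e^{-t})$. Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ equal to $1$ on
$(-\infty,2]$ and to $0$ on $[3,\infty)$. Fix also a smooth probability density
$\vartheta$ supported in the unit ball of $\mathbb{R}^D$.

\begin{definition}
Let $\varepsilon\in(0,1]$ and $a_t=\varepsilon t^{-t}$. Let the
\textbf{coefficients} $b_{i,t,c}$ be independent random vectors with density
$\vartheta$, and put
\[
V_i(x)=\sum_{t\geq t_*}a_t\sum_{c\in\mathcal{C}_t}
\chi\big(e^td(x,c)\big)\,E_{t,c}(x)\,b_{i,t,c},
\qquad g_i(x)=f_i\big(\exp_xV_i(x)\big).
\]
We call $\mathcal{G}=(\X;g_1,\dots,g_m)$ the \textbf{random perturbation} of
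$\mathcal{F}$ of size $\varepsilon$.
\end{definition}

The bumps of one scale have bounded overlap, and $\sum_t t^{-t}e^{jt}<\infty$
for every $j$. So $V_i\to0$ in $C^\infty$ and $g_i\to f_i$ in $C^r$ as
$\varepsilon\to0$, uniformly in the coefficients. From now on $\varepsilon$ is
so small that, for all coefficients in the unit ball, $V_i$ has $C^1$ norm at
most $1$ and length less than half the injectivity radius, and $g_i$ is a
diffeomorphism. We also require $g_i$ and $g_i^{-1}$ to have Lipschitz
constants at most a fixed $\Lambda\geq2$. Until Theorem~\ref{mainthm}, the
letter $C$ denotes nonrandom constants that depend only on the data fixed so
far.

\begin{lemma}\label{noise}
Suppose that $c\in\mathcal{C}_t$ and $d(x,c)\leq e^{-t}$. Condition on all
coefficients except $b_{i,t,c}$.
\begin{enumerate}
\item The probability that $g_i(x)$ lies in a given ball of radius $\eta$ is at
most $C(\eta/a_t)^D$.
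\item For every $y$, the total variation distance between the laws of $g_i(x)$
and $g_i(y)$ is at most $Cd(x,y)/a_t$.
\end{enumerate}
\end{lemma}

\proof
For $y\in B(c,2e^{-t})$ we have $V_i(y)=W(y)+a_tE_{t,c}(y)b_{i,t,c}$, where the
field $W$ is fixed by the conditioning. The density of $\exp_yV_i(y)$ at $z$ is
\[
a_t^{-D}\,\vartheta\Big(a_t^{-1}E_{t,c}(y)^{-1}\big(\exp_y^{-1}z-W(y)\big)\Big)
\]
multiplied by the Jacobian of $\exp_y^{-1}$ at $z$. It is at most $Ca_t^{-D}$,
which gives (1) because $f_i^{-1}$ is Lipschitz. Its derivative in $y$ is at
most $Ca_t^{-D-1}$ and vanishes for $z$ outside a set of volume $Ca_t^D$.
Integration along a shortest geodesic gives (2) when $d(x,y)\leq e^{-t}$.
Otherwise (2) is trivial, since $a_t\leq e^{-t}$.
\qed

Let $\mathbb{F}$ be the free group on the letters $1,\dots,m$. Write $|w|$ for
the length of $w\in\mathbb{F}$, and $w\mapsto g_w$ for the action of
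$\mathbb{F}$ on $\X$ defined by $\mathcal{G}$. A word is \textit{positive} if it
contains no inverse letters.

Relations at a point will be recorded by graphs. A \textit{graph} is finite,
connected and directed, with edges labelled by $1,\dots,m$. Loops and multiple
edges are allowed. Its \textit{rank} is its first Betti number. A path, which
may cross edges backwards, spells an element of $\mathbb{F}$ from right to
left. The closed paths at a vertex spell a subgroup, the \textit{group} of the
graph, defined up to conjugacy. A \textit{fold} identifies two edges that have
the same label and either the same origin or the same terminus. A graph is
\textit{folded} if no fold is possible. We use three facts from
\cite{stallings}. A fold does not change the group. The fundamental group of a
folded graph maps injectively into $\mathbb{F}$. In a folded graph, two paths
that start at the same vertex and spell the same element end at the same
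vertex.

A \textit{core} is a folded graph of rank two in which every vertex has degree
at least two. It is shaped like a theta, a figure eight or a barbell, so its
branch vertices cut it into at most three arcs. Every folded graph of rank at
least two contains a core. A \textit{move} on a core $\Gamma$ consists of
identifying two distinct vertices, folding until a folded graph $\Gamma'$ is
reached, and selecting a core in $\Gamma'$. There is one to select, because
the group of $\Gamma'$ contains that of $\Gamma$.

\begin{lemma}\label{moves}
The selections can be made so that, whichever vertices are identified, a
sequence of moves starting from a core with at most $n$ edges has length at
most $C(\log n)^3$.
\end{lemma}

\proof
Suppose that $\Gamma$ has $e$ edges and that $o\neq o'$ are to be identified.
Let $\Gamma^+$ be $\Gamma$ with an extra edge $\alpha$ from $o$ to $o'$ that
spells the identity. It has rank three and the same group as $\Gamma'$. The map
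$\Gamma\to\Gamma'$ is onto and locally injective, so $\Gamma'$ is a core
whenever it has rank two.

A \textit{bridge} is an edge whose removal disconnects a graph. Define the
\textit{weight} of a graph to be the number of edges plus the number of
bridges. A closed path crosses a bridge an even number of times. Hence a bridge
of $\Gamma'$ either has two preimages in $\Gamma$ or has a preimage that is a
bridge of $\Gamma^+$. This gives
\begin{equation}\label{weight}
\mathrm{weight}(\Gamma')\leq e+\#\{\text{edges of $\Gamma$ that are bridges of
$\Gamma^+$}\}\leq\mathrm{weight}(\Gamma).
\end{equation}

The branch vertices, together with $o$ and $o'$, cut $\Gamma$ into at most five
open arcs. The longest, $I$, has at least $e/5$ edges. Some component $\Theta$
of $\Gamma^+\setminus I$ has rank at least two. There are three cases.

(a) \textit{The group of $\Theta$ is not cyclic.} Then the image of $\Theta$ in
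$\Gamma'$ has rank at least two and at most $4e/5$ edges. Select a core in it.

In the remaining cases the group of $\Theta$ is cyclic. Since $\Gamma$ is
folded, $\Theta$ then contains $\alpha$, and each component of
$\Theta\setminus\alpha$ has rank exactly one.

(b) \textit{The graph $\Theta\setminus\alpha$ is connected.} Its group at $o$
is a free factor $\langle u\rangle$ of the group $\langle u,v\rangle$ of
$\Gamma$. Let $w$ be spelled by a path from $o$ to $o'$ in
$\Theta\setminus\alpha$. Then $w\notin\langle u,v\rangle$, because $o\neq o'$.
The group $\langle u,w\rangle$ of $\Theta$ has a generator $z$, and so $u=z^j$
with $|j|\geq2$. The group of $\Gamma'$ is
$\langle u,v,w\rangle=\langle z,v\rangle$. It is not abelian, so it is free on
$z$ and $v$. Select $\Gamma'$ itself. The induced map on first homology has
determinant of absolute value at least two.

(c) \textit{The graph $\Theta\setminus\alpha$ has two components.} These are
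the two components of $\Gamma\setminus I$. So the edges of $I$ are bridges of
$\Gamma$ but not of $\Gamma^+$, and $\Theta=\Gamma^+\setminus I$. The group of
$\Gamma^+$ is generated by that of $\Theta$ and one more element, so $\Gamma'$
has rank two. Select $\Gamma'$. By (\ref{weight}) the weight drops by at least
$e/5$, which is at least a tenth of its value.

The number of edges never increases, so there are at most $C\log n$ moves of
type (a). In a sequence with no move of type (a) the weight never increases,
so there are at most $C\log n$ moves of type (c). Finally, consider $s$
consecutive moves of type (b). Their composition sends edges to edges. In the
homology bases given by spanning trees its matrix has entries of absolute value
at most $n$. Comparing determinants gives $2^s\leq2n^2$.
\qed

A \textit{realization} of a graph, with \textit{error} at most $\eta$, assigns
a point $z_o\in\X$ to each vertex $o$ so that $d(g_i(z_o),z_{o'})\leq\eta$ for
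every edge from $o$ to $o'$ labelled $i$. If two vertices placed within $\eta'$
of each other are identified, and either position is kept, the error becomes at
most $\eta+(\Lambda+1)\eta'$. The vertices identified by a fold are within
$2\Lambda\eta$ of each other. So a fold multiplies the error by at most
$5\Lambda^2$.

\begin{lemma}\label{close}
With probability one the following holds for all large $t$. Every realization,
with error at most $t^{-3t}$, of a core with at most $t$ edges places two
distinct vertices within $10e^{-t}$ of each other.
\end{lemma}

\proof
Suppose that $(z_o)$ is a counterexample. Choose a rooted spanning tree. Let
$\alpha_1,\alpha_2$ be the two other edges, with labels $i_1,i_2$. Move the
root to a nearest point $x$ of a fixed $t^{-3t}$-net of $\X$. Then place the
other vertices so that the tree has error zero. The new positions $z'_o$
satisfy $d(z_o,z'_o)\leq C^tt^{-3t}$. For large $t$ there are therefore
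$c_1,c_2\in\mathcal{C}_t$ such that

(i) the points $z'_o$ are more than $9e^{-t}$ apart, and the origin of
$\alpha_j$ is placed within $e^{-t}$ of $c_j$;

(ii) the errors along $\alpha_1$ and $\alpha_2$ are at most $C^tt^{-3t}$.

There are at most $C^tt^{3Dt}$ choices of the core, the rooted tree, $x$, $c_1$
and $c_2$. Fix one choice. Distinct edges with the same label have distinct
origins. So, under (i), the coefficients $b_{i_1,t,c_1}$ and $b_{i_2,t,c_2}$
are different variables, and $\alpha_j$ is the only edge labelled $i_j$ whose
origin is placed within $3e^{-t}$ of $c_j$. It follows that the $z'_o$ are the
positions that would be obtained with these two coefficients set to zero.

Condition on all other coefficients. This fixes those positions. If they
satisfy (i), the error along $\alpha_j$ depends only on $b_{i_j,t,c_j}$. By
Lemma~\ref{noise}(1), the probability of (i) and (ii) is at most
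$(C^tt^{-3t}/a_t)^{2D}$. Summing over the choices, a counterexample exists with
probability at most $C^tt^{-Dt}$. The Borel--Cantelli lemma completes the
proof.
\qed

The next theorem removes the separation requirement. The bound in it is very
small, but it will be applied only to very short words.

\begin{theorem}\label{freethm}
With probability one the following holds for all large $n$. If
$u,v\in\mathbb{F}$ have length at most $n$, and there is $x\in\X$ with
\[
\max\{d(g_u(x),x),\,d(g_v(x),x)\}\leq\exp\big(-e^{(\log n)^4}\big),
\]
then $u$ and $v$ commute.
\end{theorem}

\proof
Assume the conclusion of Lemma~\ref{close}, and suppose that $u$ and $v$ do not
commute. Form two loops at one vertex that spell $u$ and $v$, and place their
vertices along the corresponding orbits of $x$. Fold this graph and pass to a
core. For large $n$ the result has at most $2n$ edges and a realization with
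error at most $e^{-\tau_0}$, where $\tau_0=\frac12e^{(\log n)^4}$.

Now consider any core with at most $2n$ edges, realized with error at most
$e^{-\tau}$, where $n^3\leq\tau\leq\tau_0$. Put
$t=\lfloor\tau/(3\log\tau)\rfloor$. Then $t\geq n^2$ and
$e^{-\tau}\leq t^{-3t}$. By Lemma~\ref{close}, two vertices are placed within
$10e^{-t}$ of each other. Make the move that identifies them, selecting as in
Lemma~\ref{moves}. It involves at most $2n$ folds, so the new core is realized
with error at most
\[
C^ne^{-t}\leq\exp\big(-\tau/(7\log\tau_0)\big).
\]
Starting from $\tau_0$, this can be repeated at least
$\log(\tau_0/n^3)/\log(7\log\tau_0)$ times. That number is of order
$(\log n)^4/\log\log n$, which contradicts Lemma~\ref{moves} for large $n$.
\qed

\section{\label{chaos}Attractors of the chaos game}

Three lemmas precede the main theorem. They concern one large scale $t$ at a
time, and we put
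\[
\rho=e^{-t},\qquad K=\lceil(\log t)^2\rceil,\qquad L=K^2 .
\]
Let $g_i^0$ be the map obtained from $g_i$ by setting the coefficients of scale
$t$ to zero. Whatever those coefficients are, $g_i$ is within $Ca_t\leq\rho$ of
$g_i^0$ when $t$ is large. Let $\mathcal{D}_t$ be the following event: any two
elements $u,v\in\mathbb{F}$ of length at most $3L$ commute if $g^0_u$ and
$g^0_v$ move a common point by at most $e^{-t/2}$. This event does not depend
on the coefficients of scale $t$. Since $C^L\rho\leq e^{-t/2}$ and
$(\log 3L)^4=o(\log t)$, Theorem~\ref{freethm} shows that almost surely
$\mathcal{D}_t$ holds for all large $t$.

Fix $x\in\X$ and $1\leq J\leq3t^4$, and consider the following experiment. We
make $2t$ \textit{runs}, one after another, each starting at $x$. A run
consists of $J$ \textit{blocks} of $L+1$ steps, so there are $N=2tJ$ blocks in
all. Each step is assigned an independent letter with law $p$. A step from $y$
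with letter $i$ ends within $\rho$ of $g_i^0(y)$, at a point that may depend in
any way on the letters chosen so far. The last step of each block is
\textit{marked}. A marked step is \textit{isolated} if its starting point is
more than $6\rho$ from the starting point of every other step of the
experiment.

\begin{lemma}\label{isolated}
Given $q,\beta>0$, the following holds for all $t$ beyond a nonrandom bound.
Fix maps $g_i^0$ for which $\mathcal{D}_t$ holds, and suppose that
$\min p_i\geq q$. Then, in every such experiment, the probability that no
marked step is isolated is at most $\beta^N$.
\end{lemma}

\proof
Put $\delta=e^{-3t/4}$ and $\theta=1-q$. Every letter has probability at most
$\theta$, because $m\geq2$. Up to $L$ consecutive steps of a run follow the
maps $g_i^0$ with error at most $C^L\rho$. For each fixed $C$ and large $t$ we
have $C^L\rho\leq\delta$ and $C^L\delta\leq e^{-t/2}$. Call $z$
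\textit{recurrent} if $d(g_u^0(z),z)\leq\delta$ for some positive word $u$ with
$1\leq|u|\leq L$. We need two counts, valid for all $y,y'\in\X$.

(A) \textit{At most $4L+1$ positive words $w$ of length at most $L$ satisfy
$d(g^0_w(y),y')\leq2\delta$.} If $w_0$ is one of them, the elements $w_0^{-1}w$
move $y$ by at most $e^{-t/2}$. They commute, by $\mathcal{D}_t$, and so lie in
a cyclic subgroup of $\mathbb{F}$. Such a subgroup has at most $4L+1$ elements
of length at most $2L$.

(B) \textit{For at most two positive words $w$ of length $L$ is $g_w^0(y)$
within $\delta$ of a recurrent point.} For each such $w$ there is a nonempty
positive word $u$, with $|u|\leq L$, such that $w^{-1}uw$ moves $y$ by at most
$e^{-t/2}$. These elements commute, so they have the same axis in the Cayley
tree of $\mathbb{F}$. A positive word is cyclically reduced, so the axis of $u$
contains the identity and that of $w^{-1}uw$ contains $w^{-1}$. A line in a
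tree has at most two vertices at distance $L$ from a given vertex.

Let $z_1,\dots,z_N$ be the starting points of the marked steps, and let
$z_0=x$. Let $Y_j$ consist of the starting points of all steps before block
$j$, together with the points $g_v^0(z_l)$ for $0\leq l<j$ and
$v\in\mathbb{F}$, $|v|\leq K$. This set is known when block $j$ begins. Call
the block \textit{spoiled} if $z_j$ is recurrent or lies within $\delta$ of
$Y_j$. By (A) and (B), whatever the past, the conditional probability of this
is at most
\[
q_1=(4L+3)\,N\big(L+1+(2m+1)^K\big)\,\theta^L .
\]

Number all steps of the experiment consecutively. Call step $n$ a \textit{hit}
if step $n-K$ belongs to the same run, and step $n$ starts within $6\rho$ of
the starting point of a marked step numbered at most $n-K$. Condition on the
letters of all steps before step $n-K$. By (A), the probability that step $n$
is a hit is at most
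\[
q_2=(4L+1)\,N\,\theta^K .
\]
Since $N\leq6t^5$, both $q_1$ and $Lq_2$ tend to zero as $t\to\infty$,
uniformly in $J$.

Suppose that no marked step is isolated. For each unspoiled block $j$ choose a
step $n(j)$, other than the marked step of that block, that starts within
$6\rho$ of $z_j$. It is not in an earlier block, because $z_j$ is far from
$Y_j$. For the same reason it is not among the first $K$ steps of a run. It is
not in the same run as block $j$ and within $L$ steps of its marked step,
because $z_j$ is not recurrent. Therefore step $n(j)$ is a hit.

Moreover $|n(j)-n(l)|\geq K$ for unspoiled blocks $l<j$. Otherwise the two hits
would belong to the same run, and $z_j$ would be within $C^K\rho\leq\delta$ of
$g_v^0(z_l)$ for some $v\in\mathbb{F}$ with $|v|<K$.

Let $h=\lceil N/2\rceil$. We have shown that there are either $h$ spoiled
blocks or $h$ hits spaced at least $K$ apart. For any prescribed positions of
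these, the conditional bounds can be multiplied. The probability in question is
thus at most
\[
2^Nq_1^h+\binom{N(L+1)}{h}q_2^h\leq(4q_1)^h+\big(2e(L+1)q_2\big)^h ,
\]
which is at most $\beta^N$ for large $t$.
\qed

From now on $T$ is the transition operator of $\mathcal{G}$. Let $\overline{T}$
be its average over the coefficients of scale $t$, with all other coefficients
fixed. We split one block into two parts:
\[
T^{L+1}=S+\Delta,\qquad S=T^L\,\overline{T},\qquad
\Delta=T^L\,(T-\overline{T}).
\]
The first part is smoothing. Indeed Lemma~\ref{noise}(2) gives, for large $t$,
\begin{equation}\label{smooth}
\|S\psi\|+\Lip(S\psi)\leq(1+C\Lambda^L/a_t)\|\psi\|\leq2^{t^2}\|\psi\|.
\end{equation}
For the second part the obvious bounds are
\begin{equation}\label{crude}
\|\Delta\psi\|\leq2\|\psi\|,\qquad
\Lip(\Delta\psi)\leq2\Lambda^{L+1}\Lip\,\psi .
\end{equation}
Its powers are much smaller than these suggest.

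\begin{lemma}\label{cancel}
With probability one, for every probability vector $p$ and all $t$ beyond a
bound depending on $\mathcal{G}$ and $p$,
\[
\|\Delta^J\psi\|\leq C\,2^{-J}\big(\|\psi\|+\Lip\,\psi\big)
\]
for all $1\leq J\leq3t^4$ and all Lipschitz functions $\psi$.
\end{lemma}

\proof
It is enough to treat the vectors with $\min p_i\geq q$, for each rational
$q>0$. Let $\gamma=4^{-D}/2$ and $\beta=\gamma/(2e)$, and let $t$ be large
enough for Lemma~\ref{isolated}. Fix the coefficients of all scales other than
$t$ so that $\mathcal{D}_t$ holds. Denote by $b$ the array of coefficients of
scale $t$. We claim that, for fixed $x$, $p$, $J$ and a fixed continuous
$\phi:\X\to[0,1]$,
\begin{equation}\label{moment}
\mathbb{E}_b\big[(\Delta^J\phi(x))^{2t}\big]\leq(2\beta)^N,\qquad N=2tJ .
\end{equation}

Let $b^1,\dots,b^N$ be independent copies of $b$. For $\sigma\in\{0,1\}^N$
perform the experiment as follows. A step with letter $i$ applies $g_i$,
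computed from the array $b$. The only exception is that the marked step of
block $j$ uses $b^j$ in place of $b$ when $\sigma_j=1$. Let $y_1,\dots,y_{2t}$
be the endpoints of the runs. Expanding each factor $T-\overline{T}$ shows that
the left side of (\ref{moment}) equals
\begin{equation}\label{expand}
\sum_{\sigma}(-1)^{\sigma_1+\dots+\sigma_N}\,
\mathbb{E}\big[\phi(y_1)\cdots\phi(y_{2t})\big],
\end{equation}
where the expectation is over the letters and all the arrays.

A \textit{configuration} is a choice of $\sigma$, the letters and the arrays.
On the configurations with an isolated marked step, define a transformation as
follows. Let $j$ be the first block whose marked step is isolated, and let $z$
be the starting point of that step. Replace $\sigma_j$ by $1-\sigma_j$.
Exchange the entries of $b$ and $b^j$ that belong to centres
$c\in\mathcal{C}_t$ with $d(c,z)\leq3\rho$.

The marked step of block $j$ then uses the same values as before. No other step
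is affected by the exchanged entries, since no other step starts within $3\rho$
of one of these centres. By induction along the steps, every run is unchanged.
In particular $j$ and $z$ are unchanged, so the transformation is an
involution. Its domain splits into finitely many invariant pieces, according to
$j$ and the set of centres. On each piece it changes $\sigma_j$ and applies a
fixed permutation to independent, identically distributed coordinates. Thus it
preserves the product of counting measure and probability. It also preserves
the integrand of (\ref{expand}) and reverses the sign in front of it. These
configurations therefore contribute zero.

For fixed $\sigma$ and fixed arrays, Lemma~\ref{isolated} bounds the
probability of the remaining configurations by $\beta^N$. This proves
(\ref{moment}). By Markov's inequality,
\begin{equation}\label{markov}
\mathbb{P}_b\big(|\Delta^J\phi(x)|>\gamma^J\big)\leq e^{-2tJ}.
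\end{equation}

For each $J$ fix a partition of unity $\{\phi_l\}$ with at most $C4^{DJ}$
members. Each $\phi_l$ is to have Lipschitz constant at most $C4^J$ and support
in a ball $B(w_l,2\cdot4^{-J})$. By (\ref{crude}), and because $\Delta$ depends
on $p$ with Lipschitz constant at most $CL$ in the operator norm, the function
$(x,p)\mapsto\Delta^J\phi_l(x)$ has Lipschitz constant at most $e^{CJL}$. Apply
(\ref{markov}) to every $\phi_l$ at every point of a sufficiently fine
nonrandom net of pairs $(x,p)$. At most $e^{CJL}$ applications are needed.
Outside an event of probability at most
\[
\sum_{J\geq1}e^{CJL-2tJ}\leq2e^{-t},
\]
we obtain $\|\Delta^J\phi_l\|\leq2\gamma^J$ for all $l$, $J$ and $p$ under
consideration. By the Borel--Cantelli lemma, and since $\mathcal{D}_t$
eventually holds, this is almost surely true for all large $t$.

Finally, $\psi$ differs from $\sum_l\psi(w_l)\phi_l$ by at most
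$2\cdot4^{-J}\Lip\,\psi$. Hence
\[
\|\Delta^J\psi\|\leq C4^{DJ}\gamma^J\|\psi\|+2^{J+1}4^{-J}\Lip\,\psi ,
\]
which is the required bound.
\qed

Let $\mathcal{B}_t$ be the set of functions with $\|\psi\|\leq1$ and
$\Lip\,\psi\leq2^{t^3}$. These are increasing compact subsets of $C(\X)$. The
next lemma says that iteration carries each of them close to a much smaller
one.

\begin{lemma}\label{regular}
With probability one, for every $p$ there is $t_0$ with the following property.
If $t>s\geq t_0$, $n\geq t^5$ and $\psi\in\mathcal{B}_t$, then $T^n\psi$ is
within $2^{-s}$ of $\mathcal{B}_s$.
\end{lemma}

\proof
Assume the conclusion of Lemma~\ref{cancel}. We first show that, for large $t$,
\begin{equation}\label{onestep}
\psi\in\mathcal{B}_t,\quad t^4\leq n\leq3t^4\quad\Longrightarrow\quad
T^n\psi\text{ is within }2^{-t}\text{ of }\mathcal{B}_{t-1}.
\end{equation}
Write $n=J(L+1)+l$ with $0\leq l\leq L$, so that $2t^3\leq J\leq3t^4$. Put
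$\psi'=T^l\psi$. Expanding $(S+\Delta)^J$ according to the first factor $S$
gives
\[
T^n\psi=\Delta^J\psi'+\sum_{j=0}^{J-1}\Delta^jS\,T^{(J-1-j)(L+1)}\psi' .
\]
By Lemma~\ref{cancel} the first term has norm at most $C\Lambda^L2^{-t^3}$. By
the same lemma and (\ref{smooth}), the terms with $j\geq2t^2$ have total norm
at most $C2^{-t^2}$. By (\ref{smooth}) and (\ref{crude}), the sum of the other
terms has Lipschitz constant at most
\[
2t^2\,(2\Lambda^{L+1})^{2t^2}\,2^{t^2}\leq2^{(t-1)^3}.
\]
Truncate this sum to $[-1,1]$. That increases neither its Lipschitz constant
nor its distance from $T^n\psi$, and (\ref{onestep}) follows.

Now let $n\geq t^5$. Let $t'$ be the largest integer with
$\sum_{s<u\leq t'}u^4\leq n$. Then $t'\geq t$. Since $(t'+1)^4\leq2t'^4$, we
can write $n=\sum_{s<u\leq t'}n_u$ with $u^4\leq n_u\leq3u^4$. Start from
$\psi\in\mathcal{B}_{t'}$ and apply (\ref{onestep}) at the scales
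$t',t'-1,\dots,s+1$. Because $\|T\|=1$, the total error is at most
$\sum_{u>s}2^{-u}=2^{-s}$.
\qed

\begin{theorem}\label{mainthm}
Let $\mathcal{F}$ be any IFS of $m\geq2$ diffeomorphisms of $\X$, and let
$\mathcal{G}$ be its random perturbation of sufficiently small size. With
probability one, $\mathcal{G}$ has finitely many minimal sets $A_1,\dots,A_k$,
and the following hold for every probability vector $p$.

(i) There are exactly $k$ ergodic stationary measures $\nu_1,\dots,\nu_k$. The
support of $\nu_i$ is $A_i$, and $\mathcal{G}(A_i)=A_i$.

(ii) For every $x_0\in\X$, almost surely there is an index $i$ such that the
random orbit of $x_0$ draws $A_i$ and
\[
\frac1n\sum_{j=0}^{n-1}\delta_{x_j}\longrightarrow\nu_i\quad\text{weakly}.
\]
The probability of the index $i$ is a continuous function of $x_0$, equal to
one on $A_i$. Thus each $A_i$ is an attractor of the chaos game.

(iii) There are an integer $\ell\geq1$, a projection $\Pi$ of finite rank on
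$C(\X)$, and constants $c_1,c_2>0$ such that, for all $n$ and all Lipschitz
$\psi$,
\[
\|T^{\ell n}\psi-\Pi\psi\|\leq c_1e^{-c_2n^{1/6}}\big(\|\psi\|+\Lip\,\psi\big).
\]

(iv) The measures are stochastically stable. That is, let $T_j$ be transition
operators with $\|T_j\psi-T\psi\|\to0$ for every $\psi\in C(\X)$, and let
$\mu_j$ be stationary for $T_j$. Then every weak limit point of $(\mu_j)$ is a
convex combination of $\nu_1,\dots,\nu_k$.

In particular, the systems with these properties are dense in
$\mathrm{Diff}^r(\X)^m$ for every $1\leq r\leq\infty$.
\end{theorem}

\proof
Fix a system $\mathcal{G}$ that satisfies the conclusion of
Lemma~\ref{regular}, and fix $p$. By that lemma the sequence $(T^n\psi)$ is
totally bounded for every Lipschitz $\psi$, and hence for every
$\psi\in C(\X)$. We use the following form of the
Jacobs--de Leeuw--Glicksberg theorem \cite{dLG}. If an operator $T$ of norm at
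most one on a Banach space has relatively compact orbits, then some projection
$\Pi$ is a limit point of $(T^n)$, as $n\to\infty$, in the strong operator
topology. Such a $\Pi$ commutes with $T$, and $T^n(I-\Pi)\psi\to0$ for every
$\psi$. In our case $\Pi$ is also positive and has norm one.

Let $\mathcal{E}$ be the range of $\Pi$. By Lemma~\ref{regular} and the density
of Lipschitz functions, the unit ball of $\mathcal{E}$ is within $2^{-s}$ of
$\mathcal{B}_s$ for every $s\geq t_0$. It is therefore compact, and
$\mathcal{E}$ has finite dimension. On $\mathcal{E}$ the identity is a limit
point of $(T^n)$, so $T$ is an isometry there. In particular it is
diagonalizable over $\mathbb{C}$, with eigenvalues of modulus one.

These eigenvalues are roots of unity. Suppose that $T\psi=\lambda\psi$, where
$|\lambda|=1$ and $\psi$ is a continuous complex function of norm one. At a
point where $|\psi|=1$, strict convexity of the disc gives
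$\psi\circ g_i=\lambda\psi$ for all $i$. At such a point $x$ it follows that
$T^n(\psi^j)(x)=\lambda^{jn}\psi(x)^j$ for all $j,n\geq1$. As $n\to\infty$, the
left side differs by $o(1)$ from a fixed linear combination of the $n$th powers
of the eigenvalues on $\mathcal{E}$. So every $\lambda^j$ is one of these
finitely many eigenvalues. Consequently $T^\ell\Pi=\Pi$ for some $\ell\geq1$.

We now prove (iii). Let $s_1=\max\{t_0,4\}$. Since $\mathcal{B}_{s_1}$ is
compact, there is a single $n_0$ such that $\|T^{n_0}(I-\Pi)\phi\|\leq1/4$ for
all $\phi\in\mathcal{B}_{s_1}$. Suppose that $\|\psi\|+\Lip\,\psi\leq1$, and
put
\[
\psi_n=T^n(I-\Pi)\psi,\qquad e_n=\|\psi_n\|.
\]
The sequence $e_n$ is nonincreasing and at most $2$. Take
$s\geq\max\{s_1,10\}$ and $n\geq n'=(s+1)^5$. Both $T^n\psi$ and $T^n\Pi\psi$
are within $2^{-s}$ of $\mathcal{B}_s$. Suppose that $e_n\geq2^{-s/2}$.
Subtracting, dividing by $e_n$ and truncating shows that $\psi_n/e_n$ is within
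$2^{1-s/2}$ of $\mathcal{B}_{s+1}$. By Lemma~\ref{regular}, $\psi_{n+n'}/e_n$
is then within $2^{1-s/2}+2^{-s_1}\leq1/8$ of $\mathcal{B}_{s_1}$. Apply
$T^{n_0}(I-\Pi)$, which has norm at most two. This gives
\[
e_{n+n'+n_0}\leq e_n/2 .
\]
After at most $s$ repetitions we find that $e_n\leq2^{-s/2}$ whenever
$n\geq(s+1)(n'+n_0)$. Hence $e_n\leq c_1e^{-c_2n^{1/6}}$, and (iii) follows.

Next we prove (i). The Ces\`aro averages of $T^n\psi$ converge uniformly to the
continuous function
\[
P\psi=\frac1\ell\sum_{j=0}^{\ell-1}T^j\Pi\psi\in\mathcal{E}.
\]
A stationary measure satisfies $\nu(\psi)=\nu(P\psi)$, so it is determined by
its restriction to $\mathcal{E}$. Distinct ergodic measures are mutually
singular and hence linearly independent. There are thus only finitely many,
$\nu_1,\dots,\nu_k$, and every stationary measure is a convex combination of
them.

Let $A_i$ be the support of $\nu_i$. Stationarity gives
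$\mathcal{G}(A_i)=A_i$. By the ergodic theorem $P\psi=\nu_i(\psi)$ holds
$\nu_i$-almost everywhere, and so everywhere on $A_i$ by continuity. The $A_i$
are therefore disjoint. Every nonempty compact $B$ with
$\mathcal{G}(B)\subset B$ carries a stationary measure, and so contains some
$A_i$. It follows that the $A_i$ are exactly the minimal sets. In particular
they do not depend on $p$.

For (ii), let $\psi$ be the distance to $A_1\cup\dots\cup A_k$. For each $x$
the functional $\phi\mapsto P\phi(x)$ is a stationary measure, so $P\psi=0$.
The terms defining $P\psi$ are nonnegative, so $\Pi\psi=0$. The bound on $e_n$
now gives
\[
\sum_n\mathbb{E}\,\psi(x_n)=\sum_nT^n\psi(x_0)<\infty .
\]
Thus $\psi(x_n)\to0$ almost surely. The $A_i$ are disjoint compact invariant
sets and the maps are Lipschitz. Hence there is a single index $i$ with
$d(x_n,A_i)\to0$.

For $\phi\in C(\X)$, the variables $\phi(x_{n+1})-T\phi(x_n)$ are bounded
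martingale differences, so their averages tend to zero almost surely. As in
\cite{breiman}, apply this to a countable dense set of functions. Almost
surely, then, every limit point of the empirical measures is stationary. It is
carried by $A_i$, and so it equals $\nu_i$. Since $\nu_i$ has support $A_i$,
every point of $A_i$ is a limit point of the orbit, and the orbit draws $A_i$.
Finally, let $\phi_i$ be continuous, equal to one on $A_i$ and to zero on the
other minimal sets. The probability of the index $i$ is
$\lim T^n\phi_i(x_0)=\Pi\phi_i(x_0)$, which is continuous and equals one on
$A_i$.

Statement (iv) follows from (i), because every weak limit point of $(\mu_j)$ is
stationary for $T$. Density follows because $\mathcal{G}\to\mathcal{F}$ in
$C^r$ as $\varepsilon\to0$.
\qed

Something remains true for the more general random orbits of \cite{BV}, in which
each letter merely has conditional probability at least $q>0$ given the past.
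For the systems of Theorem~\ref{mainthm}, the set of limit points of such an
orbit almost surely contains one of $A_1,\dots,A_k$. The argument is that of
\cite{BV}. Given $\eta>0$, every point has a positive word that first leads it
close to some $A_i$ and then takes it to within less than $\eta$ of every point
of $A_i$. By compactness these words can be chosen with length at most some
$M$. Each block of $M$ steps begins with the appropriate word with conditional
probability at least $q^M$, so this happens infinitely often. As there are only
$k$ minimal sets, one of them serves for a sequence $\eta\to0$.

\section{\label{examples}Examples}

\begin{example}
An arbitrarily small noise that takes only two values removes the Newhouse
phenomenon.
\end{example}

Let $f$ be a surface diffeomorphism with infinitely many attracting periodic
orbits \cite{newhouse}. Each of these orbits is an attractor of the chaos game
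for $(\X;f,f)$. By Theorem~\ref{mainthm} there are $g_1$ and $g_2$, as close to
$f$ as desired, such that choosing between them by coin tossing leaves finitely
many attractors. The finiteness theorem of \cite{araujo} obtains this effect
from absolutely continuous noise.

\begin{example}
Strong hyperbolicity does not make the perturbation unnecessary.
\end{example}

On $\X=\mathbb{R}^2/\mathbb{Z}^2$ let $f_1$ and $f_2$ be given by the matrices
\[
\begin{pmatrix}2&1\\1&1\end{pmatrix}\qquad\text{and}\qquad
\begin{pmatrix}1&1\\1&2\end{pmatrix}.
\]
Every nonempty positive word in these maps is an Anosov diffeomorphism. For
each $n$, however, the points of exact order $n$ form a finite invariant set.
There are thus infinitely many minimal sets and infinitely many ergodic
stationary measures. At the origin the conclusion of Theorem~\ref{freethm}
fails as well.

\begin{example}
The period $\ell$ in Theorem~\ref{mainthm} cannot be omitted, and
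Definition~\ref{attractdef} cannot be replaced by the stricter notion of
attractor used in \cite{BV}.
\end{example}

Let $f$ have an attracting orbit of period two. Choose disjoint compact
neighborhoods $U_0$ and $U_1$ of its two points, each mapped by $f$ into the
interior of the other. Every IFS $\mathcal{G}$ whose maps are close to $f$ has
a minimal set $A\subset U_0\cup U_1$, and $A$ meets both neighborhoods. For
$x\in A$ the sets $\mathcal{G}^n(\{x\})$ lie alternately in $U_0$ and $U_1$.
They do not converge to $A$, as the definition in \cite{BV} would require, and
the powers $T^n$ do not converge either. For a dense set of these systems,
Theorem~\ref{mainthm} nevertheless shows that the chaos game started near $A$
draws $A$ with probability close to one.

\end{document}
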